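\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}

\begin{document}
\title[Splitting of manifolds without conjugate points]{Killing vector fields and the splitting of \\ manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

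\begin{abstract}
Let $M$ be a complete simply connected Riemannian manifold without conjugate points whose isometry group satisfies the duality condition, as happens whenever $M$ covers a manifold of finite volume. We prove that $M$ is the Riemannian product of a Euclidean space, a symmetric space of non-compact type, and a manifold with a discrete isometry group. This extends Eberlein's decomposition theorem from non-positive curvature to all metrics without conjugate points. No compactness and no curvature bound is assumed. It follows that a complete manifold of finite volume without conjugate points, with an irreducible universal cover, is locally symmetric unless its fundamental group has finite index in the isometry group of that cover. It also follows that a simply connected homogeneous space without conjugate points is symmetric exactly when its isometry group is unimodular. Finally, we prove that all bounded isometries of $M$ are Clifford--Wolf translations.
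\smallskip

\textbf{Mathematics Subject Classification (2020)}: 53C24, 53C20, 53C30, 53C35, 22E46.

\textbf{Key words}: Killing vector field; conjugate point; duality condition; de Rham decomposition; symmetric space; Clifford--Wolf translation
\end{abstract}

\maketitle

\section{Introduction}

In \cite{XN}, Xu and Nikonorov determined the position of a bounded Killing vector field with respect to a Levi decomposition of a Lie algebra of isometries. Their result is algebraic and holds for every Riemannian metric. In non-positive curvature such algebraic information controls the metric itself. Wolf \cite{Wo} proved that the bounded isometries of a Hadamard manifold are the translations of its Euclidean de Rham factor. Chen and Eberlein \cite{CE} studied isometry groups with a recurrence property, the duality condition, which is enjoyed by all lattices. Building on their work, Eberlein \cite{Eb82} proved that a Hadamard manifold whose isometry group has this property is the product of a Euclidean space, a symmetric space of non-compact type, and a manifold with a discrete isometry group. This describes all its Killing vector fields, bounded or not.

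It is a long-standing problem to decide which rigidity theorems of non-positive curvature depend only on the absence of conjugate points; see Section 7 of \cite{BM}. The best known positive answer is the theorem of Hopf and Burago--Ivanov \cite{BI} that tori without conjugate points are flat. Results on fundamental groups can be found in \cite{CS,IK}. Here we consider the following instance of this problem.

\begin{question}\label{question}
Does Eberlein's decomposition theorem hold for all complete simply connected Riemannian manifolds without conjugate points?
\end{question}

The duality condition says that every unit vector is non-wandering for the geodesic flow modulo isometries. The precise definition is in Section \ref{sub-duality}.

The proofs in \cite{CE,Eb82} rest on the convexity of distance functions, the flat strip theorem, and the sphere at infinity. These tools are not available for manifolds without conjugate points \cite{Bu,BM}, whose stable Jacobi fields need not even depend continuously on the geodesic \cite{BBB}. According to the recent preprint \cite{OA}, there are closed manifolds without conjugate points which carry no metric of non-positive curvature at all.

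Our first theorem deals with the Euclidean factor. We write $I(M)$ for the full isometry group of $M$ and $\fg$ for the Lie algebra of all Killing vector fields.

\begin{theorem}\label{theorem 1}
Let $M$ be a complete simply connected Riemannian manifold without conjugate points. Then we have the following:
\begin{enumerate}
\item Every bounded Killing vector field on $M$ is parallel;
\item If $I(M)$ satisfies the duality condition, then every Abelian subalgebra of $\fg$ which is invariant under $I(M)$ consists of parallel vector fields.
\end{enumerate}
\end{theorem}

Part (1) is elementary, and we include it for comparison; see \cite{OS,BN} for earlier related results. The point of part (2) is that nothing is assumed about the growth of the vector fields. With its help we answer Question \ref{question} affirmatively.

\begin{theorem}\label{theorem 2}
Let $M$ be a complete simply connected Riemannian manifold without conjugate points, and assume that $I(M)$ satisfies the duality condition. Then $M$ is isometric to a Riemannian product
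\begin{equation}\label{splitting}
M=\R^k\times M_s\times M_d,
\end{equation}
where $M_s$ is a symmetric space of non-compact type and $I(M_d)$ is discrete. Any of the three factors may be a point.
\end{theorem}

By the uniqueness of the de Rham decomposition, the factors in \eqref{splitting} are unique and
\begin{equation}\label{isometries}
I(M)=I(\R^k)\times I(M_s)\times I(M_d).
\end{equation}
Neither hypothesis can be dropped. The geometries $\mathrm{Nil}$ and $\mathrm{Sol}$ satisfy the duality condition, and non-symmetric homogeneous spaces of negative curvature have no conjugate points, but none of these splits as in \eqref{splitting}.

Outside non-positive curvature, the closest earlier results concern covers of closed manifolds. Farb and Weinberger \cite{FW} proved that a closed aspherical Riemannian manifold is an orbibundle with locally homogeneous fibers, which come from the identity component of the isometry group of its universal cover. If the fundamental group has no nontrivial normal Abelian subgroup, they obtain a warped product on a finite cover. Watkins \cite[Section 6]{Wa} used this to extend Eberlein's theorem to covers of closed manifolds without focal points. These arguments depend on compactness, and we do not use them.

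Our proof is based on a quadratic form on $\fg$ which increases along the geodesic flow. Recurrence turns this monotonicity into pointwise inequalities for Killing vector fields. For an Abelian ideal, the inequalities force constant length. For a semi-simple $\fg$, they force the Killing tensor defined by the Casimir element to have constant eigenvalues. All orbits then have the same dimension, and this makes up for the lack of Cartan's fixed point theorem.
\smallskip

For manifolds of finite volume, Theorem \ref{theorem 2} has the following consequence.

\begin{theorem}\label{theorem 3}
Let $\Gamma\backslash M$ be a complete Riemannian manifold of finite volume without conjugate points, where $M$ is simply connected. Then $M$ splits as in \eqref{splitting}. If $k=0$, then a finite cover of $\Gamma\backslash M$ is a Riemannian product $(\Gamma_s\backslash M_s)\times(\Gamma_d\backslash M_d)$, where $\Gamma_d$ has finite index in $I(M_d)$.
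\end{theorem}

\begin{corollary}\label{corollary}
In Theorem \ref{theorem 3}, assume that $\dim M\geq2$, that $k=0$, and that no finite cover of $\Gamma\backslash M$ is a nontrivial Riemannian product. Then we have the following:
\begin{enumerate}
\item Either $\Gamma\backslash M$ is locally symmetric, or $\Gamma$ has finite index in $I(M)$;
\item The manifold $\Gamma\backslash M$ is an arithmetic locally symmetric space iff $\Gamma$ has infinite index in its commensurator in $I(M)$.
\end{enumerate}
\end{corollary}

The duality condition does not require the existence of a lattice. So Theorem \ref{theorem 2} also applies to homogeneous spaces. The next theorem extends results of Heintze \cite{He} and Azencott--Wilson \cite{AW} on homogeneous spaces of non-positive curvature.

\begin{theorem}\label{theorem 4}
Let $M$ be a complete simply connected Riemannian manifold without conjugate points such that $I(M)\backslash M$ is compact. Then $M$ splits as in \eqref{splitting} iff $I(M)$ is unimodular. In particular, if $M$ is homogeneous, then it is symmetric iff $I(M)$ is unimodular.
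\end{theorem}

Our last theorem returns to bounded isometries. An isometry $\gamma$ is called \emph{bounded} if the function $d(x,\gamma x)$ is bounded, and a \emph{Clifford--Wolf translation} if this function is constant.

\begin{theorem}\label{theorem 5}
Under the assumptions of Theorem \ref{theorem 2}, every bounded isometry of $M$ is a Clifford--Wolf translation. The bounded isometries form a torsion-free Abelian group, whose identity component is the translation group of the factor $\R^k$.
\end{theorem}

For central deck transformations of a closed manifold, the first assertion is known \cite{CS,IK}. We do not prove that this Abelian group is connected, as it is in non-positive curvature. That would give the center theorem for manifolds without conjugate points, for which we refer to \cite{Di}.
\smallskip

Section 2 collects the background on Lie groups, stable Jacobi fields and the duality condition. Theorem \ref{theorem 1} and Theorem \ref{theorem 2} are proved in Section 3. The remaining results are deduced in Section 4.

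\section{Preliminaries in Lie theory and geodesic flows}

From now on, $M$ is a smooth, complete, connected and simply connected Riemannian manifold without conjugate points. So each $\exp_x$ is a diffeomorphism and all geodesics are minimizing. We may assume $\dim M\geq2$. We denote by $SM$ the unit tangent bundle, by $\varphi_t$ the geodesic flow, and by $c_v$ the geodesic with $\dot c_v(0)=v$. Isometries act on $SM$ by their differentials.

\subsection{Some facts on Lie groups and isometric actions}\label{sub-lie}

Let $G$ be the identity component of $I(M)$. Both groups act properly on $M$. We identify $\mathrm{Lie}(G)$ with $\fg$, choosing the sign so that the brackets agree. Then $\Ad(g)X=g_*X$ for $g\in I(M)$. The isotropy algebra at $x$ is $\fg_x=\{X\in\fg\,|\,X(x)=0\}$.

If a group $L$ of isometries fixes $x$, then $\exp_x$ is $L$-equivariant. So the fixed point set of $L$ is
\begin{equation}\label{fixed}
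M^L=\exp_x\bigl((T_xM)^L\bigr),
\end{equation}
which is a closed submanifold diffeomorphic to a Euclidean space.

We will use two classical theorems. By Smith's theorem, a finite $2$-group acting smoothly on a Euclidean space has a fixed point (see Chapter III of \cite{Br}). By the Cartan--Malcev--Iwasawa theorem, every compact subgroup of a connected Lie group lies in a maximal compact subgroup, which is connected and whose inclusion is a homotopy equivalence (see Chapter 14 of \cite{HN}).

Now assume that $\fg$ is semi-simple, with Killing form $B$. We refer to Chapters VI and VII of \cite{Kn} for what follows. Each maximal compact subgroup $K$ of the group of inner automorphisms $\mathrm{Inn}(\fg)$ corresponds to a Cartan decomposition $\fg=\fk+\fp$ with Cartan involution $\theta$. We use the norm $\|X\|^2=-B(X,\theta X)$ on $\fg$. Let $\fa$ be a maximal Abelian subspace of $\fp$, let $\fa^+$ be a closed Weyl chamber, and let $\fn$ be the sum of the \emph{negative} restricted root spaces. Then $\fp=K\fa$ and $[\fa,\fn]=\fn$. The $B$-orthogonal complement of $\fn+\theta\fn$ is the centralizer of $\fa$.

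\begin{lemma}\label{lemma KAK}
For every automorphism $\alpha$ of the semi-simple Lie algebra $\fg$ there is $m\in K$ such that $\|\alpha m^{-1}X\|\leq\|X\|$ for all $X\in\fa+\fn$.
\end{lemma}

\begin{proof}
All Cartan involutions are conjugate under $\mathrm{Inn}(\fg)$. So $\alpha=l\beta$, where $\beta$ is inner and $l$ is an automorphism commuting with $\theta$. Write $\beta=m'e^{\ad P}m$ with $m,m'\in K$ and $P\in\fa^+$. The map $lm'$ preserves the norm, and $e^{\ad P}$ does not increase it on $\fa+\fn$.
\end{proof}

\subsection{Stable Jacobi fields}

Fix $v\in SM$ and identify the spaces $\dot c_v(t)^\perp$ with $v^\perp$ by parallel translation. Let $R(t)=R(\cdot,\dot c_v)\dot c_v$ be the Jacobi operator. For $T\neq0$, let $D_T$ be the operator solution of $D''+RD=0$ with $D_T(0)=\Id$ and $D_T(T)=0$, and put $U_T(v)=D_T'(0)$. The following lemma goes back to Green \cite{Gr}; see also Section 2 of \cite{Eb73}. It needs no curvature bound.

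\begin{lemma}\label{lemma Green}
The operators $U_T(v)$ are symmetric and depend continuously on $v$. For $0<S<T$ they satisfy $U_S(v)\leq U_T(v)\leq U_{-1}(v)$, so that $U(v)=\lim_{T\to+\infty}U_T(v)$ exists. The solution of $D''+RD=0$ with $D(0)=\Id$ and $D'(0)=U(v)$ is invertible for all $t$, and $D'(t)D(t)^{-1}=U(\varphi_tv)$.
\end{lemma}

The family $U$ is equivariant under isometries. It may be discontinuous, but we have
\begin{equation}\label{bound}
\|U(v)\|\leq C(v):=\max\{\|U_1(v)\|,\|U_{-1}(v)\|\},
\end{equation}
and $C$ is a continuous function on $SM$.

For a normal Jacobi field $J$ along $c_v$, put $p(t)=J'(t)-U(\varphi_tv)J(t)$.

\begin{lemma}\label{lemma monotone}
For each $v\in SM$ there is a function $\lambda_v(t)$, tending to $+\infty$ as $t\to+\infty$, such that every normal Jacobi field $J$ along $c_v$ satisfies
$$
\langle p(t),J(t)\rangle\geq\langle p(0),J(0)\rangle+\lambda_v(t)\,|p(0)|^2,\quad\forall\,t>0.
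$$
\end{lemma}

\begin{proof}
Let $D$ be as in Lemma \ref{lemma Green}, and put $W(t)=\int_0^t(D^*D)^{-1}ds$. Since $D'D^{-1}$ is symmetric, $DW$ solves the Jacobi equation. Hence $D_T(t)=D(t)\bigl(\Id-W(t)W(T)^{-1}\bigr)$, which gives $W(T)^{-1}=U(v)-U_T(v)\to0$. So the least eigenvalue $\lambda_v(t)$ of the positive definite operator $W(t)$ tends to $+\infty$.

Comparing initial values, we get $J=D\bigl(J(0)+Wp(0)\bigr)$, and then $p=(D^*)^{-1}p(0)$. Therefore $\langle p(t),J(t)\rangle=\langle p(0),J(0)\rangle+\langle W(t)p(0),p(0)\rangle$, which proves the lemma.
\end{proof}

\subsection{The duality condition}\label{sub-duality}

\begin{definition}
A subgroup $L\subset I(M)$ satisfies the \emph{duality condition} if for every $v\in SM$ there are $w_j\in SM$, $g_j\in L$ and $t_j\to+\infty$ such that $w_j\to v$ and $g_j\varphi_{t_j}w_j\to v$. The vector $v$ is \emph{$L$-recurrent} if we can take $w_j=v$ for all $j$.
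\end{definition}

For Hadamard manifolds this is equivalent to the definition of Chen and Eberlein (see Section III.1 of \cite{Ba}). If a subgroup satisfies the duality condition, then so does $I(M)$. By a \emph{recurrent} vector we mean an $I(M)$-recurrent one. The next two lemmas are standard.

\begin{lemma}\label{lemma dense}
The group $L$ satisfies the duality condition iff the $L$-recurrent vectors are dense in $SM$. If $M=M_1\times M_2$ and $I(M)=I(M_1)\times I(M_2)$ satisfies the duality condition, then so does each $I(M_i)$.
\end{lemma}

\begin{proof}
Dense recurrence clearly implies the duality condition. Conversely, fix a distance $\rho$ inducing the topology of $SM$. Let $O_j$ be the set of all $v$ with $\rho(g\varphi_tv,v)<1/j$ for some $g\in L$ and $t>j$. It is open, and it is dense by the duality condition. By Baire's theorem $\bigcap_jO_j$ is dense, and it consists of $L$-recurrent vectors.

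For the second statement, if $(v_1,v_2)$ is recurrent and $v_i\neq0$, then $v_i/|v_i|$ is recurrent in $SM_i$.
\end{proof}

\begin{lemma}\label{lemma examples}
A subgroup $L\subset I(M)$ satisfies the duality condition in each of the following cases:
\begin{enumerate}
\item $L$ is the deck group of a Riemannian covering of a manifold of finite volume;
\item $L$ is closed and unimodular, and $L\backslash M$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Poincar\'e recurrence theorem and Lemma \ref{lemma dense}, it suffices to find a finite flow-invariant measure of full support on the separable metrizable space $L\backslash SM$. In case (1) we take the Liouville measure.

In case (2), let $\nu$ be the Liouville measure of $SM$. Since the action is proper and cocompact, there is a continuous function $\chi\geq0$ on $SM$ with compact support such that $\int_L\chi(gv)\,dg=1$ for all $v$. For continuous $L$-invariant $f$, put $\mu(f)=\int\chi f\,d\nu$. This defines a finite measure of full support on $L\backslash SM$. If $\chi'$ is another such function, then unimodularity gives
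$$
\int\chi f\,d\nu=\iint\chi(v)\chi'(gv)f(v)\,dg\,d\nu
=\iint\chi(g^{-1}v)\chi'(v)f(v)\,dg\,d\nu=\int\chi'f\,d\nu.
$$
Taking $\chi'=\chi\circ\varphi_t$, we see that $\mu$ is flow-invariant.
\end{proof}

\section{Proof of Theorem \ref{theorem 1} and Theorem \ref{theorem 2}}

\subsection{Two key lemmas}

Let $X\in\fg$ and $v\in S_xM$. We put $X_v^\perp=X(x)-\langle X,v\rangle v$ and
$$
p_v(X)=\nabla_vX-U(v)X_v^\perp\in v^\perp,\qquad q_v(X)=\langle p_v(X),X(x)\rangle.
$$
So $p_v$ is a linear map and $q_v$ is a quadratic form on $\fg$. They satisfy $q_{gv}(\Ad(g)X)=q_v(X)$ for $g\in I(M)$. Since $U(v)$ is symmetric, while $\nabla X$ and $\nabla Y$ are skew-symmetric, we have
\begin{equation}\label{bracket}
\langle p_v(X),Y\rangle-\langle p_v(Y),X\rangle
=\langle\nabla_vX,Y\rangle-\langle\nabla_vY,X\rangle=\langle[X,Y],v\rangle
\end{equation}
for all $X,Y\in\fg$.

Part (1) of the next lemma is a variant of the fact that bounded Jacobi fields are stable \cite{Eb73}. Its hypothesis is the approximate stability used by Zeghib \cite{Ze} in Lorentzian geometry.

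\begin{lemma}\label{lemma key}
Assume that $v_j=g_j\varphi_{t_j}v\to v$ in $SM$, where $g_j\in I(M)$ and $t_j\to+\infty$. Then we have the following:
\begin{enumerate}
\item If $X_j\to X$ in $\fg$ and the sequence $\Ad(g_j)X_j$ is bounded in $\fg$, then $p_v(X)=0$;
\item If $\fb$ is an Abelian subalgebra of $\fg$, then $q_{v_j}\geq0$ on $\Ad(g_j)\fb$ for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Killing vector field $X$ restricts to a Jacobi field along $c_v$, and $\langle X,\dot c_v\rangle$ is constant. So its normal part is a normal Jacobi field with derivative $\nabla_{\dot c_v}X$. Lemma \ref{lemma monotone} gives
\begin{equation}\label{main inequality}
q_{v_j}(\Ad(g_j)X)=q_{\varphi_{t_j}v}(X)\geq q_v(X)+\lambda_v(t_j)\,|p_v(X)|^2,\quad\forall\,X\in\fg.
\end{equation}

(1) Apply \eqref{main inequality} to $X_j$. The vectors $v_j$ stay in a compact set, so the left side is bounded by \eqref{bound}. The numbers $q_v(X_j)$ are bounded as well. Since $\lambda_v(t_j)\to+\infty$, we get $p_v(X)=\lim p_v(X_j)=0$.

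(2) Write $\fb=\fb_0\oplus\fb_1$, where $\fb_0=\fb\cap\ker p_v$, and decompose $X=X_0+X_1$ accordingly. By \eqref{bracket}, we have $\langle p_v(X_1),X_0\rangle=\langle p_v(X_0),X_1\rangle=0$. Hence $q_v(X)=q_v(X_1)$. Since $p_v$ is injective on $\fb_1$, there is a constant $c$ with
$$
|q_v(X)|\leq c\,|p_v(X_1)|^2=c\,|p_v(X)|^2,\quad\forall\,X\in\fb.
$$
So the right side of \eqref{main inequality} is non-negative on $\fb$ as soon as $\lambda_v(t_j)\geq c$.
\end{proof}

\begin{lemma}\label{lemma parallel}
Let $X\in\fg$ satisfy
\begin{equation}\label{one sided}
\langle\nabla_vX,X\rangle\geq-C(v)\,|X_v^\perp|^2,\quad\forall\,v\in SM,
\end{equation}
or the same inequality with the opposite sign on the left side. Then $X$ is parallel.
\end{lemma}

\begin{proof}
We first show that $|X|$ is constant. Let $X(x)\neq0$, put $e=X(x)/|X(x)|$, and let $c$ be the maximum of $C$ on $S_xM$. Using the assumption for both $v$ and $-v$, we get $|\langle\nabla_vX,X\rangle|\leq c\,|X_v^\perp|^2$ on $S_xM$. In particular $\langle\nabla_eX,X\rangle=0$. For a unit vector $w\perp e$, the choice $v=e\cos s+w\sin s$ gives
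$$
|\sin s|\cdot|\langle\nabla_wX,X\rangle|\leq c\,|X(x)|^2\sin^2s.
$$
Letting $s\to0$, we get $\langle\nabla_wX,X\rangle=0$. So $d|X|^2$ vanishes wherever $X\neq0$. It also vanishes at the zeros of $X$. Hence $|X|$ is constant, and we may assume $|X|=1$.

The rest of the argument is well known; compare \cite{BN}. Let $Ew=\nabla_wX$. Then $EX=-\frac12\,\mathrm{grad}\,|X|^2=0$, so the integral curves of $X$ are geodesics. The Killing identity $\nabla_wE=R(w,X)$ shows that $E$ is parallel along them. Differentiating $EX=0$, we get $R(w,X)X=-E^2w=E^*Ew$. If $E\neq0$ at some point, then along the integral curve through that point the Jacobi operator has a parallel unit eigenvector field $w(t)$ with a constant eigenvalue $\kappa^2>0$. The Jacobi field $\sin(\kappa t)\,w(t)$ gives a pair of conjugate points, which is impossible. So $E=0$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem 1}}

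(1) Assume $|X|\leq b$ on $M$. Let $J$ be the normal part of $X$ along $c_v$, and put $f(t)=1-t/T$. The index form of $fJ$ on $[0,T]$ equals
$$
\int_0^T(f')^2|J|^2dt-\langle J'(0),J(0)\rangle.
$$
By the index lemma, it is at least the index form of the Jacobi field $D_T(t)J(0)$, which is $-\langle U_T(v)J(0),J(0)\rangle$. So
$$
\langle\nabla_vX,X\rangle\leq\langle U_T(v)X_v^\perp,X_v^\perp\rangle+b^2/T.
$$
Letting $T\to+\infty$, we get $\langle\nabla_vX,X\rangle\leq C(v)|X_v^\perp|^2$. By Lemma \ref{lemma parallel}, $X$ is parallel.

(2) Let $\fb$ be an $I(M)$-invariant Abelian subalgebra and $X\in\fb$. Let $v$ be recurrent, with $v_j=g_j\varphi_{t_j}v\to v$. Since $\Ad(g_j)\fb=\fb$, Lemma \ref{lemma key}(2) gives $q_{v_j}(X)\geq0$ for large $j$. By \eqref{bound}, the inequality \eqref{one sided} holds at these $v_j$. Both of its sides are continuous on $SM$. So it holds at $v$, and then everywhere by Lemma \ref{lemma dense}. By Lemma \ref{lemma parallel}, $X$ is parallel.

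Theorem \ref{theorem 1} is proved.

\subsection{Proof of Theorem \ref{theorem 2}}

By de Rham's theorem, $M=\R^k\times M'$, where $M'$ has no nonzero parallel vector field and $I(M)=I(\R^k)\times I(M')$. The factor $M'$ has no conjugate points, and $I(M')$ satisfies the duality condition by Lemma \ref{lemma dense}. So we may assume that $M$ has no nonzero parallel vector field. We may also assume $\fg\neq0$, since otherwise $I(M)$ is discrete. We divide the argument into four claims.
\smallskip

{\bf Claim 1:} $\fg$ is semi-simple.

Otherwise the last nonzero term of the derived series of the radical is an Abelian subalgebra preserved by all automorphisms of $\fg$. By Theorem \ref{theorem 1}(2) it consists of parallel vector fields, a contradiction. This proves Claim 1.
\smallskip

For $v\in T_xM$, we can now define $Z_v\in\fg$ by
$$
B(Z_v,X)=\langle X(x),v\rangle,\quad\forall\,X\in\fg.
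$$
This is the moment map of the action. It is smooth on $TM$ and linear on each $T_xM$, and it satisfies
\begin{equation}\label{moment}
Z_{\varphi_tv}=Z_v,\qquad Z_{gv}=\Ad(g)Z_v,\quad\forall\,g\in I(M).
\end{equation}
The image of $T_xM$ is the $B$-orthogonal complement $\fg_x^\perp$ of $\fg_x$. We define a smooth field of operators by $A_xv=Z_v(x)$. It is symmetric, because $\langle Av,w\rangle=B(Z_v,Z_w)$.
\smallskip

{\bf Claim 2:} The eigenvalues of $A_x$, with their multiplicities, do not depend on $x$.

Let $v$ be recurrent, with $v_j=g_j\varphi_{t_j}v\to v$. By \eqref{moment}, $\Ad(g_j)Z_v=Z_{v_j}\to Z_v$. So Lemma \ref{lemma key}(1) gives $p_v(Z_v)=0$, and then \eqref{bound} gives
\begin{equation}\label{Casimir}
|\nabla_vZ_v|\leq C(v)\,\bigl|Av-\langle Av,v\rangle v\bigr|.
\end{equation}
Here and below, $\nabla Z_v$ is the covariant derivative of the Killing vector field $Z_v$, with $v$ fixed. Both sides of \eqref{Casimir} are continuous, so it holds for all $v\in SM$. In particular, $\nabla_vZ_v=0$ for every eigenvector $v$ of $A$.

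Let $\{X_i\}$ and $\{X^i\}$ be $B$-dual bases of $\fg$. Then $Z_v=\sum_i\langle X_i,v\rangle X^i=\sum_i\langle X^i,v\rangle X_i$ and $\langle Av,v\rangle=\sum_i\langle X_i,v\rangle\langle X^i,v\rangle$. So for $v,w\in T_xM$,
$$
\langle(\nabla_wA)v,v\rangle=2\langle\nabla_wZ_v,v\rangle=-2\langle\nabla_vZ_v,w\rangle.
$$
This vanishes when $v$ is an eigenvector. Choose an orthonormal basis $\{e_i\}$ of $T_xM$ with $Ae_i=a_ie_i$. Then for every integer $r\geq1$,
$$
d(\mathrm{tr}\,A^r)(w)=r\sum_ia_i^{r-1}\langle(\nabla_wA)e_i,e_i\rangle=0.
$$
So all the functions $\mathrm{tr}\,A^r$ are constant, which proves Claim 2.
\smallskip

Fix $o\in M$. Let $H$ be the identity component of the isotropy subgroup of $G$ at $o$. It is compact, and its Lie algebra is $\fh=\fg_o$. Let $N$ be the normalizer of $H$ in $G$, and put $F=M^H$. The group $N$ preserves $F$. By \eqref{fixed}, $F$ is diffeomorphic to a Euclidean space.
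\smallskip

{\bf Claim 3:} The group $N$ is connected, the map $G\times_NF\to M$ given by $[g,x]\mapsto gx$ is a homeomorphism, and $H$ is a maximal compact subgroup of $G$.

The form $B$ is negative definite on $\fg_x$, because the isotropy subgroups are compact and $\fg$ has trivial center. So $\fg=\fg_x\oplus\fg_x^\perp$, and evaluation at $x$ is injective on $\fg_x^\perp$. It follows that
$$
\mathrm{rank}\,A_x=\dim\fg-\dim\fg_x.
$$
By Claim 2, $\dim\fg_x$ is constant. By the slice theorem, $\fg_y$ is $G$-conjugate to a subalgebra of $\fg_x$ for all $y$ near $x$. Since $M$ is connected, every isotropy algebra is therefore $G$-conjugate to $\fh$. Moreover, $F=\{x\in M\,|\,\fg_x=\fh\}$.

Thus each $G$-orbit meets $F$, and if $x$ and $gx$ both lie in $F$, then $g\in N$. So $G\times_NF\to M$ is a smooth bijection. By Sard's theorem and the invariance of domain, the two manifolds have the same dimension and the map is a homeomorphism.

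We have presented the contractible space $M$ as a fiber bundle over $G/N$ with the contractible fiber $F$. So all homotopy groups of $G/N$ vanish, and the inclusion $N\subset G$ is a weak homotopy equivalence. In particular $N$ is connected. Choose maximal compact subgroups $K_0$ of $N$ and $K_1$ of $G$ with $H\subset K_0\subset K_1$. The inclusion $K_0\subset K_1$ is a weak homotopy equivalence of closed connected manifolds. So their dimensions agree, and $K_0=K_1$.

It remains to show that $H=K_0$. Let $T$ be a maximal torus of $K_0$, and put $T_j=\{t\in T\,|\,t^{2^j}=e\}$. By Smith's theorem, the finite $2$-group $T_j$ has a fixed point in $F$. By \eqref{fixed}, the sets $F\cap M^{T_j}=M^{HT_j}$ form a decreasing sequence of nonempty connected closed submanifolds. Such a sequence is constant once its dimension has stabilized. Since $\bigcup_jT_j$ is dense in $T$, the torus $T$ fixes a point of $F$. The isotropy algebra at that point is $\fh$, so $T\subset H$. But $H$ is normal in $K_0$, and the conjugates of $T$ cover $K_0$. Hence $H=K_0$, which proves Claim 3.
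\smallskip

Choose a maximal compact subgroup $K$ of $\mathrm{Inn}(\fg)$ containing $\Ad(H)$, and keep the notation of Section \ref{sub-lie}. Then $\fh\subset\fk$. Equality does not follow from Claim 3 alone, because $G$ might have an infinite center. To exclude this we use recurrence once more.
\smallskip

{\bf Claim 4:} We have $\fh=\fk$, and $\fg$ has no nonzero compact ideal.

We first prove that for every $v\in SM$,
\begin{equation}\label{parabolic}
B(mZ_v,\fn)=0\quad\text{for some }m\in K.
\end{equation}
Since $K$ is compact, this is a closed condition on $v$. So we may assume that $g_j\varphi_{t_j}v\to v$ with $g_j\in I(M)$ and $t_j\to+\infty$. Apply Lemma \ref{lemma KAK} to $\Ad(g_j)$ to obtain $m_j\in K$, and pass to a subsequence with $m_j\to m$. For $X\in\fa+\fn$, the sequence $\Ad(g_j)m_j^{-1}X$ is bounded. So $p_v(m^{-1}X)=0$ by Lemma \ref{lemma key}(1). For $X,Y\in\fa+\fn$, the identity \eqref{bracket} now gives
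$$
B(mZ_v,[X,Y])=\langle[m^{-1}X,m^{-1}Y],v\rangle=0.
$$
Since $[\fa,\fn]=\fn$, this proves \eqref{parabolic}.

By Weyl's theorem, the compact semi-simple subalgebra $[\fk,\fk]$ generates a compact subgroup $K'$ of $G$. It is normalized by $H$, so $HK'$ is a compact subgroup. By Claim 3 we get $[\fk,\fk]\subset\fh$.

Assume $\fh\neq\fk$, and choose a nonzero $Z\in\fk$ which is $B$-orthogonal to $\fh$. Then $Z$ is orthogonal to $[\fk,\fk]$, so it lies in the center of $\fk$ and is fixed by the connected group $K$. Since $Z\in\fg_o^\perp$, after rescaling we have $Z=Z_v$ for some $v\in S_oM$. So \eqref{parabolic} gives $B(Z,\fn)=0$. As $\theta Z=Z$, we also have $B(Z,\theta\fn)=0$. Hence $Z$ commutes with $\fa$, and then with $K\fa=\fp$. So $Z$ is central in $\fg$, which contradicts Claim 1. Thus $\fh=\fk$.

A compact ideal of $\fg$ lies in $\fk=\fh$, and hence in all conjugates of $\fh$. So its elements vanish at every point of $M$. This proves Claim 4.
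\smallskip

We can now construct the splitting. Let $\fp=\fp_1+\cdots+\fp_r$ be the decomposition given by the simple ideals of $\fg$. By Claim 4, the $\fp_i$ are nontrivial, irreducible and pairwise inequivalent $H$-modules. An element of $\fp$ which normalizes $\fk$ commutes with $\fk$, so it is zero. Thus $\mathrm{Lie}(N)=\fh$, and $N=H$ because $N$ is connected. By Claim 3, the smooth $G$-equivariant map
$$
\Phi:G/H\times F\to M,\qquad\Phi(gH,x)=gx,
$$
is a homeomorphism.

Let $x\in F$. Evaluation at $x$ is injective on $\fp$ and $H$-equivariant, while $H$ acts trivially on $T_xF$. By Schur's lemma, the subspaces $\fp_1(x),\dots,\fp_r(x)$ and $T_xF$ are mutually orthogonal, and
$$
\langle X(x),Y(x)\rangle=f_i(x)B(X,Y),\quad\forall\,X,Y\in\fp_i,
$$
for some positive smooth functions $f_i$ on $F$. In particular $\Phi$ is an immersion, and hence a diffeomorphism.

For $X\in\fp_i$, these relations say that $Z_{X(x)}=f_i(x)X$. So $A_xX(x)=f_i(x)X(x)$, and $f_i(x)$ is an eigenvalue of $A_x$. By Claim 2 and the connectedness of $F$, each $f_i$ is constant.

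Let $M_s$ be $G/H$ with the invariant metric given by $\sum_if_iB|_{\fp_i}$. It is a symmetric space of non-compact type. The differential of $\Phi:M_s\times F\to M$ is isometric along $\{eH\}\times F$, and then everywhere by equivariance. So $\Phi$ is an isometry. Finally, a Killing vector field of $F$ extends to a Killing vector field of $M$ tangent to the second factor. But all elements of $\fg$ are tangent to the first factor. So $I(F)$ is discrete, and we take $M_d=F$.

Theorem \ref{theorem 2} is proved.

\section{Applications of Theorem \ref{theorem 2}}

\subsection{Manifolds of finite volume}

Once Theorem \ref{theorem 2} is known, we can argue as in non-positive curvature; compare \cite{Eb82,FW}.

\begin{proof}[Proof of Theorem \ref{theorem 3}]
The first statement follows from Lemma \ref{lemma examples}(1) and Theorem \ref{theorem 2}. Assume $k=0$. Then $G$ is the identity component of $I(M_s)$ and has finite index in it. After passing to a finite cover, we have $\Gamma\subset G\times I(M_d)$. Put $\Gamma_s=\Gamma\cap G$ and $\Gamma_d=\Gamma\cap I(M_d)$.

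The discrete group $I(M_d)$ acts properly on $M_d$, and the fixed point sets of its nontrivial elements are nowhere dense. So there is a nonempty open set $O\subset M_d$ whose translates under $I(M_d)$ are pairwise disjoint. Then $(\Gamma_s\backslash M_s)\times O$ embeds as an open subset of $\Gamma\backslash M$, so $\Gamma_s$ is a lattice in $G$.

The group $G$ is semi-simple without compact factors. By the Borel density theorem, the normalizer $\Lambda$ of $\Gamma_s$ in $G$ is discrete (see Chapter V of \cite{Ra}). So $\Gamma_s$ has finite index in $\Lambda$. The projection of $\Gamma$ to $G$ takes values in $\Lambda$, and the preimage of $\Gamma_s$ is $\Gamma_s\times\Gamma_d$. Hence this product has finite index in $\Gamma$, which gives the required cover. The manifold $\Gamma_d\backslash M_d$ has finite volume and contains $[I(M_d):\Gamma_d]$ disjoint copies of $O$. So this index is finite.
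\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
By Theorem \ref{theorem 3}, either $M=M_s$ or $M=M_d$, and (1) follows. If $M=M_d$, then both conditions in (2) fail. If $M=M_s$, then $\Gamma\cap G$ is an irreducible lattice in $G$, and $G$ has finite index in $I(M)$. So (2) is Margulis' criterion: an irreducible lattice in a connected semi-simple Lie group with trivial center and without compact factors is arithmetic iff it has infinite index in its commensurator (see Chapter IX of \cite{Ma}).
\end{proof}

In particular, if an irreducible $M$ covers two manifolds of finite volume which have no common finite Riemannian cover, then $M$ is symmetric.

\subsection{Cocompact isometry groups and homogeneous spaces}

\begin{proof}[Proof of Theorem \ref{theorem 4}]
If $I(M)$ is unimodular, then $M$ splits by Lemma \ref{lemma examples}(2) and Theorem \ref{theorem 2}. Conversely, if $M$ splits, then all three factors in \eqref{isometries} are unimodular.

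If $M$ is homogeneous and splits, then the discrete group $I(M_d)$ is transitive on $M_d$. So $M_d$ is a point and $M$ is symmetric. Conversely, if $M$ is symmetric, then it has no compact factor because it is contractible. So it splits as in \eqref{splitting}.
\end{proof}

The same proof shows that a homogeneous $M$ is symmetric as soon as some closed unimodular subgroup of $I(M)$ acts on it with a compact quotient.

\subsection{Bounded isometries}

The main step in the proof of Theorem \ref{theorem 5} is a discrete counterpart of Lemma \ref{lemma key}(2), in which Busemann functions replace the forms $q_v$.

\begin{lemma}\label{lemma discrete}
Assume that $I(M)$ satisfies the duality condition, and that $\gamma\in I(M)$ has a finite conjugacy class. Then
\begin{equation}\label{convex}
d(\gamma^{-1}x,y)+d(\gamma x,y)\geq2\,d(x,y),\quad\forall\,x,y\in M,
\end{equation}
and $\gamma$ is a Clifford--Wolf translation.
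\end{lemma}

\begin{proof}
For $v\in SM$, let
$$
b_v(z)=\lim_{t\to+\infty}\bigl(d(z,c_v(t))-t\bigr)=\inf_{t}\bigl(d(z,c_v(t))-t\bigr)
$$
be the Busemann function. For $\sigma$ in the conjugacy class of $\gamma$, put $\beta_\sigma(v)=b_v(\sigma c_v(0))$. This function is upper semi-continuous on $SM$, being an infimum of continuous functions. Since $b_v$ is $1$-Lipschitz,
$$
\beta_\sigma(\varphi_tv)=b_v(\sigma c_v(t))+t
$$
is non-decreasing in $t$. The finite sum $\beta=\sum_\sigma\beta_\sigma$ is $I(M)$-invariant.

Let $v\in S_xM$ be recurrent, with $v_j=g_j\varphi_{t_j}v\to v$. Then
$$
\beta(v)\geq\limsup_j\beta(v_j)=\limsup_j\beta(\varphi_{t_j}v).
$$
So each of the non-decreasing functions $\beta_\sigma(\varphi_tv)$ is constant for $t\geq0$. For $y=c_v(t)$ with $t\geq0$, this gives $b_v(\gamma y)=b_v(\gamma x)-t$. Therefore
$$
0=b_v(x)\leq d(x,\gamma y)+b_v(\gamma x)-t\leq d(\gamma^{-1}x,y)+d(\gamma x,y)-2t.
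$$
By Lemma \ref{lemma dense}, this proves \eqref{convex} for a dense set of pairs $(x,y)$, and hence for all pairs.

Taking $y=\gamma x$, we get $d(\gamma^{-1}x,\gamma x)=2d(x,\gamma x)$. So if $\gamma x\neq x$, the segments joining consecutive points $\gamma^jx$ fit together to form a geodesic. Since all geodesics are minimizing,
\begin{equation}\label{powers}
d(x,\gamma^jx)=j\,d(x,\gamma x),\quad\forall\,x\in M,\ j\geq1.
\end{equation}
Thus $d(x,\gamma x)=\lim_jd(x,\gamma^jx)/j$, and this limit does not depend on $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem 5}]
By \eqref{isometries}, a bounded isometry of $M$ is a product of bounded isometries of the three factors. By Wolf's theorem \cite{Wo}, the first is a translation of $\R^k$ and the second is trivial.

Let $\gamma$ be a bounded isometry of $M_d$. Its conjugates move a given point by uniformly bounded distances. Since $I(M_d)$ is discrete and acts properly, there are only finitely many of them. The group $I(M_d)$ satisfies the duality condition by Lemma \ref{lemma dense}. So $\gamma$ is a Clifford--Wolf translation by Lemma \ref{lemma discrete}, and the first assertion follows.

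By \eqref{powers}, the discrete group of bounded isometries of $M_d$ is torsion-free. A torsion-free group with finite conjugacy classes is Abelian \cite{Ne}. This gives the second assertion.
\end{proof}

\end{document}
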